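# The inhomogeneous Landau equation with bounded measurable initial data: well-posedness and Lipschitz stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spatially inhomogeneous Landau equation is locally well posed for large initial data that are only bounded and measurable, decay polynomially in velocity, and have no vacuum. All exponents $-3\le\gamma\le1$ are covered, including the Coulomb case. Solutions are unique among bounded weak solutions, and depend on their data in a Lipschitz way in a weighted $L^2$ norm. The proof replaces pointwise bounds on derivatives by a tent space estimate for the dissipation, and pairs it with a Carleson embedding theorem for velocity averages.

*Keywords:* Landau equation, uniqueness, tent spaces, Carleson measures, velocity averaging.

**Contents**

1. Introduction
2. Review on the linear equation
3. Tent space estimates for the dissipation
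4. Velocity averages and Carleson measures
5. Existence, uniqueness, and stability of bounded weak solutions

Appendix A. The linear Cauchy problem

## 1. Introduction

We study the Cauchy problem for the Landau equation on $\mathbb R^3_x\times\mathbb R^3_v$,
$$
\partial_tf+v\cdot\nabla_xf=\operatorname{div}_v\big(a[f]\nabla_vf-b[f]f\big),\qquad f(0)=f_0, \tag{1.1}
$$
where $-3\le\gamma\le1$ and
$$
a[f]=\Phi*_vf,\qquad b[f]=-2(|z|^\gamma z)*_vf,\qquad \Phi(z)=|z|^\gamma(|z|^2I-z\otimes z).
$$
The Coulomb interaction is $\gamma=-3$. With $\langle v\rangle=(1+|v|^2)^{1/2}$, we take measurable data such that
$$
0\le f_0\le N_0\langle v\rangle^{-23} \tag{1.2}
$$
for some $N_0$. We also assume that there is no vacuum: there are $\delta>0$, $r\in(0,1]$ and $R\ge0$ such that
$$
\text{for each }x_0\text{ there is }|v_0|\le R\text{ with }f_0\ge\delta\text{ a.e. on }B(x_0,r)\times B(v_0,r). \tag{1.3}
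$$
No continuity, smallness, or decay in $x$ is required.

For $\gamma<0$, Henderson, Snelson and Tarfulea [HST2] constructed solutions from bounded measurable data. They proved uniqueness only for Hölder continuous data without vacuum, which left open whether a discontinuous datum determines its solution. Henderson and Wang [HW] lowered the requirement to Hölder continuity in $x$ and a logarithmic modulus of continuity in $v$. For $\gamma\ge0$, Snelson and Taylor [ST] obtained existence under sub-exponential decay, and uniqueness again for Hölder data without vacuum. We remove the continuity assumption altogether. To our knowledge, this is the first uniqueness theorem for (1.1) with general large discontinuous data.

Three related results should be mentioned. Fournier [F] proved uniqueness of bounded solutions in the spatially homogeneous Coulomb case. Alonso, Gualdani and Sun [AGS] proved uniqueness of continuous or bounded solutions for a class of Landau-type equations; as far as we know, their results do not cover large discontinuous solutions of (1.1). Deng and Sakamoto [DS] treated large weak solutions of the non-cutoff Boltzmann equation with moderately soft potentials and Gaussian weights. The last two works estimate a difference of solutions in norms of negative order, as we also do.

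### 1.1. Tent spaces and Carleson measures

Let $f,g$ be two solutions and $w=f-g$. Apart from weights, the energy estimate for $w$ leaves the term
$$
\iiint|a[w]|^2|\nabla_vg|^2\,dv\,dx\,dt. \tag{1.4}
$$
In [HST2, HW, ST], derivatives of $g$ are bounded uniformly in $x$ by Schauder estimates, and Gronwall's lemma is applied. For bounded data, scaling offers only $|\nabla_vg|^2+|\nabla_v^2g|\lesssim1/t$, which is not integrable. The modulus of continuity serves to improve this rate.

We follow instead the method of Auscher and Portal [AP], who prove maximal regularity in the tent spaces of [CMS] for parabolic equations with bounded measurable coefficients. They do not bound gradients at a fixed time. They integrate them over Whitney regions by Caccioppoli's inequality. Where the resulting bounds just fail to be summable, Nash's Hölder estimate supplies the missing power. Carleson norms for critical nonlinear parabolic problems go back to Koch and Tataru [KT].

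In the kinetic setting, these two steps show that the dissipation measure $d\mu=\big(\int\langle v\rangle^{34}|\nabla_vg|^2dv\big)\,dx\,dt$ satisfies
$$
\mu\big((t-\rho,t)\times B(x,\rho)\big)\lesssim\rho^3(\rho/t)^\alpha,\qquad0<\rho\le t, \tag{1.5}
$$
for some $\alpha>0$. For $\rho=t$ this is Carleson's condition, that is, a bound in the tent space $T^\infty$. Note that the boxes follow the scaling of free transport.

### 1.2. Velocity averages

The coefficient $a[w]$ is an average of $w$ in velocity. For every $\sigma<1/2$, it is controlled by a weighted $H_v^{-\sigma}$ norm of $w$. Such averages gain regularity [GLPS, B]. In the energy class they gain almost half a derivative in $x$, and half a derivative is the borderline for having a trace on a measure satisfying (1.5) with $\alpha=0$.

Any positive $\alpha$ therefore closes the gap, and makes the spatial frequencies much larger than $1/t$ contribute little to (1.4). At the remaining frequencies, collisions have had little time to act, and Carleson's lemma controls free transport. Thus (1.4) can be absorbed even though the Carleson norm of $\mu$ is large.

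### 1.3. The class of solutions

We consider nonnegative distributional solutions with $\langle v\rangle^{23}f\in L^\infty$ and $\nabla_vf$ locally square integrable for $t>0$, which attain their datum in $L^1_{\rm loc}$. We call them *bounded weak solutions*. We assume no lower bound on the solution, and no bound on its derivatives near $t=0$.

### 1.4. Well-posedness

Our main result is Theorem 5.4. Under (1.2) and (1.3), a bounded weak solution exists for a short time, and there is at most one on any time interval. Two solutions without vacuum satisfy
$$
\|\langle v\rangle^{23/2}(f-g)(t)\|_{L^2}\le Ce^{Ct}\|\langle v\rangle^{23/2}(f_0-g_0)\|_{L^2}, \tag{1.6}
$$
and also a localised version of this inequality. The constant depends only on $\gamma$, the weighted supremum of the solutions, and a lower bound for their mass densities.

The result has two limitations. The exponent $23$ is not optimised, and is larger than the one needed for existence in [HST2]. We also do not treat data with vacuum.

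### 1.5. Summary

The proof has three parts:

- the tent space estimate (1.5), in Theorem 3.1;
- an embedding of the kinetic energy class into $L^2(\mu;H_v^{-\sigma})$, in Theorem 4.1;
- a contraction estimate combining the two, in Proposition 5.3.

*Notation.* We set $Y=\partial_t+v\cdot\nabla_x$. Operators $\nabla$ and $\operatorname{div}$ without subscript act in $v$. The norm of $H^s(\mathbb R^3_v)$ is $\|\cdot\|_{(s)}$. We fix $\chi\in C_c^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. All constants may depend on $\gamma$.

## 2. Review on the linear equation

Given $T>0$, let $\mathcal B_N$ be the set of measurable $h$ on $(0,T)\times\mathbb R^6$ with $0\le h\le N\langle v\rangle^{-23}$. For $m>0$, let $\mathcal B_{N,m}$ consist of those $h\in\mathcal B_N$ with $\int h\,dv\ge m$ for a.e. $(t,x)$. For $h\in\mathcal B_N$ we consider
$$
Yu=\operatorname{div}(a\nabla u-bu),\qquad a=a[h],\quad b=b[h]. \tag{2.1}
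$$
We have $\operatorname{div}a=b$. The function $c=-\operatorname{div}b$ equals $2(\gamma+3)|z|^\gamma*_vh$ if $\gamma>-3$, and $8\pi h$ if $\gamma=-3$. The right-hand side of (2.1) is thus $\operatorname{div}(a\nabla u)-b\cdot\nabla u+cu$. For smooth $u$ it equals $a:\nabla^2u+cu$.

**Definition 2.1.** A *bounded weak solution* of (2.1) on $(0,T)$ with datum $u_0$ is a distributional solution $u\in\bigcup_{N'}\mathcal B_{N'}$ such that $\nabla u\in L^2_{\rm loc}((0,T)\times\mathbb R^6)$ and $u(t)\to u_0$ in $L^1_{\rm loc}$ as $t\to0$. If $h=u$, it is a bounded weak solution of (1.1).

Ellipticity is measured by the norm
$$
|\xi|_v^2=\langle v\rangle^\gamma\big(|\xi|^2+|v\times\xi|^2\big).
$$
It satisfies $\langle v\rangle^{-3/2}|\xi|\le|\xi|_v\le\langle v\rangle^{3/2}|\xi|$, and $|\xi|_v\approx|\xi|_{v_0}$ if $|v-v_0|\le1$. Bounds of the following kind are classical; see [DV, CSS].

**Lemma 2.2.** *Let $h\in\mathcal B_N$ and $10\le\kappa\le12$. Then*
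$$
a\xi\cdot\xi\lesssim N|\xi|_v^2,\qquad|b|\lesssim N\langle v\rangle^{\gamma+1},\qquad0\le c\lesssim N\langle v\rangle^\gamma, \tag{2.2}
$$
$$
c+2\kappa\langle v\rangle^{-2}\,b\cdot v\le CN,\qquad c-23\langle v\rangle^{-2}\operatorname{tr}a\le CN. \tag{2.3}
$$
*If $h\in\mathcal B_{N,m}$, then $a\xi\cdot\xi\ge c_0|\xi|_v^2$ with $c_0=c_0(N,m)>0$.*

*Proof.* Write $z=v-v_*$ and $h_*=h(v_*)$, so that $a\xi\cdot\xi=\int|z|^\gamma|z\times\xi|^2h_*\,dv_*$. We claim that
$$
|z\times\xi|^2\lesssim|z|^2\langle v_*\rangle^2\langle v\rangle^{-2}\big(|\xi|^2+|v\times\xi|^2\big).
$$
This is clear for $|v|\le1$. For $|v|>1$, split $\xi$ into components parallel and orthogonal to $v$, and use $z\times v=z\times v_*$. Now (2.2) follows from $\int|z|^\beta\langle v_*\rangle^{-21}dv_*\lesssim\langle v\rangle^\beta$, valid for $-3<\beta\le3$.

For $\gamma\le0$, (2.3) follows from (2.2). For $\gamma>0$, the two expressions in (2.3) are
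$$
2\int|z|^\gamma\Big(\gamma+3-2\kappa\frac{z\cdot v}{\langle v\rangle^2}\Big)h_*\,dv_*,\qquad
2\int|z|^\gamma\Big(\gamma+3-23\frac{|z|^2}{\langle v\rangle^2}\Big)h_*\,dv_*.
$$
As $z\cdot v\ge\langle v\rangle^2-\langle v\rangle\langle v_*\rangle$, the first bracket is at most $24\langle v_*\rangle/\langle v\rangle$, while $|z|^\gamma\le\langle v\rangle\langle v_*\rangle$. The second bracket is negative unless $|z|\le\langle v\rangle/2$, in which case $|z|\le\langle v_*\rangle$. This gives (2.3).

For the lower bound, let $|\xi|=1$. Choose $R_1$ and then $\varepsilon$, depending only on $N,m$, so that $h$ has mass at most $m/2$ outside $B(0,R_1)$, and mass at most $m/4$ in the part of this ball within distance $\varepsilon$ of the line $v+\mathbb R\xi$. The rest of the ball carries mass at least $m/4$. There we have $|z|\approx\langle v\rangle$ and
$$
|z\times\xi|\ge\max(\varepsilon,|v\times\xi|-R_1)\gtrsim1+|v\times\xi|.\qquad\square
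$$

Next comes the kinetic form of Lions's lemma; compare [D, Appendix A].

**Lemma 2.3.** *Suppose that $Yu=\operatorname{div}F+G$ with $u,\nabla u,F,G\in L^2((t_1,t_2)\times\mathbb R^6)$. Then $u\in C([t_1,t_2];L^2)$. For $U=u$ and for $U=u_+$,*
$$
\frac12\frac d{dt}\|U\|_{L^2}^2=\iint(GU-F\cdot\nabla U)\,dx\,dv.
$$

*Proof.* Mollify $u$ in $x$ and multiply by $\chi(v/n)$. The resulting $u_n,\nabla u_n,F_n,G_n$ converge in $L^2$, and $v\cdot\nabla_xu_n\in L^2$. The usual Lions lemma for the space $L^2_xH^1_v$ gives the identity for $u_n$, $(u_n)_+$ and $u_n-u_{n'}$, since the transport term integrates to zero. Hence $(u_n)$ is Cauchy in $C([t_1,t_2];L^2)$, and we pass to the limit. $\square$

In particular, bounded weak solutions are continuous in time with values in $L^2_{\rm loc}$.

Suppose now that $Yu=\operatorname{div}(a\nabla u-bu+H)$ with $u,\nabla u,H\in L^2_{\rm loc}$. Let $\psi$ be smooth and compactly supported in $(x,v)$. Apply Lemma 2.3 to $\psi u$, integrate the drift by parts, and use the Cauchy–Schwarz inequality for $a$. This gives Caccioppoli's inequality
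$$
\begin{aligned}
\frac d{dt}\iint\psi^2u^2+\iint\psi^2a\nabla u\cdot\nabla u
\le{}&\iint u^2\big(Y(\psi^2)+4a\nabla\psi\cdot\nabla\psi+2\psi\,b\cdot\nabla\psi+c\psi^2\big)\\
&-2\iint H\cdot\nabla(\psi^2u).
\end{aligned}\tag{2.4}
$$

The only regularity theorem that we use is the kinetic De Giorgi–Nash estimate of Golse, Imbert, Mouhot and Vasseur [GIMV]; see also [WZ]. Let $Q_\rho=(-\rho^2,0]\times B(0,\rho^3)\times B(0,\rho)$.

**Theorem 2.4** ([GIMV]). *Let $A$ be measurable and symmetric with $\Lambda^{-1}I\le A\le\Lambda I$, and let $|B|\le\Lambda$. Suppose that $u,S\in L^\infty(Q_1)$, $\nabla u\in L^2(Q_1)$, and*
$$
Yu=\operatorname{div}(A\nabla u)+B\cdot\nabla u+S\quad\text{in }Q_1.
$$
*Then $\|u\|_{C^\alpha(Q_{1/2})}\le C(\|u\|_{L^\infty(Q_1)}+\|S\|_{L^\infty(Q_1)})$, where $\alpha>0$ and $C$ depend only on $\Lambda$.*

## 3. Tent space estimates for the dissipation

For $0<T\le1$ and $0<\alpha<1$, let $\mathcal C_\alpha(T)$ be the set of nonnegative absolutely continuous measures $\mu$ on $(0,T)\times\mathbb R^3$ such that
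$$
\mu\big((t-\rho,t)\times B(x,\rho)\big)\le\rho^3(\rho/t)^\alpha\qquad(0<\rho\le t\le T,\ x\in\mathbb R^3). \tag{3.1}
$$
Take $\rho=t$, and cover larger balls by balls of radius $T$. This shows that $\mu$ is a Carleson measure with an absolute constant. In particular, $\int\langle x\rangle^{-4}d\mu\lesssim1$. Carleson's lemma [S, Chapter II, §2] gives
$$
\int\Theta^2d\mu\lesssim\|\Theta^*\|_{L^2(\mathbb R^3)}^2\quad\text{if }0\le\Theta(t,x)\le\Theta^*(y)\text{ whenever }|x-y|<t. \tag{3.2}
$$

**Theorem 3.1.** *There are $\alpha\in(0,1/3]$ and $C$, depending only on $\gamma,N,m$, with the following property. Let $T\le1$ and $h\in\mathcal B_{N,m}$, and let $u\in\mathcal B_N$ be a bounded weak solution of (2.1). Then*
$$
C^{-1}\Big(\int\langle v\rangle^{34}|\nabla u|^2dv\Big)\,dx\,dt\in\mathcal C_\alpha(T).
$$

*Proof.* By monotone convergence, it suffices to check (3.1) for $0<\rho<t<T$.

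**Step 1: Continuity along free trajectories.** We show that $u$ is continuous for positive times, and that
$$
|u(t,x_0,v_0)-u(t-\rho,x_0-\rho v_0,v_0)|\lesssim\langle v_0\rangle^{-22}(\rho/t)^\alpha. \tag{3.3}
$$
We use the anisotropic change of variables of [CSS]. Let $D$ be the positive symmetric matrix with $|D\xi|=|\xi|_{v_0}$. Then $\|D\|\le\langle v_0\rangle^{3/2}$ and $\|D^{-1}\|=\langle v_0\rangle^{-\gamma/2}$. Put $\theta=\frac12t\langle v_0\rangle^{-3}$ and
$$
\tilde u(s,y,p)=u\big(t+\theta s,\ x_0+\theta sv_0+\theta^{3/2}Dy,\ v_0+\theta^{1/2}Dp\big),\qquad(s,y,p)\in Q_1.
$$
Only times in $[t/2,t]$ and velocities in $B(v_0,1)$ occur. The function $\tilde u$ solves the equation of Theorem 2.4 with
$$
A=D^{-1}aD^{-1},\qquad B=-\theta^{1/2}D^{-1}b,\qquad S=\theta c\tilde u.
$$
By Lemma 2.2, $A$ is elliptic with constants depending only on $\gamma,N,m$. Moreover, $|B|\lesssim\langle v_0\rangle^{(\gamma-1)/2}\le1$ and $|\tilde u|+|S|\lesssim\langle v_0\rangle^{-23}$.

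For $\rho<\theta/4$, Theorem 2.4 bounds the left-hand side of (3.3) by $C\langle v_0\rangle^{-23}(\rho/\theta)^\alpha$. For $\rho\ge\theta/4$ this bound is trivial. Decreasing $\alpha$ so that $\alpha\le1/3$, we get (3.3).

**Step 2: Caccioppoli's inequality.** We use (2.4) on the time interval $(t-\rho,t)$, with $H=0$ and
$$
\psi(s,x,v)=\langle v\rangle^{19}\chi(v/n)\,\chi\Big(\frac{x-x_0-(s-t)v}{2\rho\langle v\rangle}\Big).
$$
We have $Y\psi=0$ and $|\nabla\psi|\lesssim\langle v\rangle^{18}$, uniformly in $n\ge1$. For fixed $(s,v)$, the $x$-support of $\psi$ has volume $O(\rho^3\langle v\rangle^3)$. The last factor in $\psi$ equals $1$ for $x\in B(x_0,\rho)$.

By (2.2), the time integral of the right-hand side of (2.4) is at most
$$
C\rho^4\int\langle v\rangle^{-46+39+3}dv\lesssim\rho^4.
$$
After a translation in $x$, the two boundary terms combine into
$$
\iint\psi(t,x,v)^2\big(u(t-\rho,x-\rho v,v)^2-u(t,x,v)^2\big)\,dx\,dv.
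$$
By (3.3), this is at most $C\rho^3(\rho/t)^\alpha\int\langle v\rangle^{38-45+3}dv$.

Finally, $\langle v\rangle^{38}a\nabla u\cdot\nabla u\ge c_0\langle v\rangle^{34}|\nabla u|^2$ and $\rho\le(\rho/t)^\alpha$. Letting $n\to\infty$ finishes the proof. $\square$

**Remark 3.2.** The initial condition was not used. By Theorem 3.1 and Lemma 2.3, when $h\in\mathcal B_{N,m}$ a datum attained in the sense of distributions is automatically attained in $L^2_{\rm loc}$.

## 4. Velocity averages and Carleson measures

This section does not involve the Landau operator. We fix $0<\alpha<1$ and set
$$
\sigma=\frac12-\frac\alpha4.
$$
Implicit constants depend only on $\alpha$.

**Theorem 4.1.** *Let $0<T\le1$ and $\mu\in\mathcal C_\alpha(T)$. Suppose that $YW=\operatorname{div}F+G$ on $(0,T)\times\mathbb R^6$, and that*
$$
E=\big\|\langle v\rangle^3(|W|+|\nabla W|+|F|+|G|)\big\|_{L^2}<\infty.
$$
*Set $E_0=\|\langle v\rangle^3W(0)\|_{L^2}$. For every $\varepsilon>0$ there is $C_\varepsilon$, depending only on $\varepsilon$ and $\alpha$, such that*
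$$
\|W\|_{L^2(\mu;H^{-\sigma})}\le\big(\varepsilon+C_\varepsilon T^{\sigma/2}\big)E+C_\varepsilon E_0.
$$

The trace $W(0)$ exists, and $E_0$ is finite, by Lemma 2.3. For the proof, we write $\mathbf W=(W,v_1W,v_2W,v_3W)$ and
$$
\mathcal E(W)^2=\|\mathbf W(0)\|_{L^2}^2+\|\mathbf W\|_{L^2_{t,x}H^1_v}^2+\|Y\mathbf W\|_{L^2_{t,x}H_v^{-1}}^2.
$$
Then $\sup_t\|\mathbf W(t)\|_{L^2}\le\mathcal E(W)\lesssim E+E_0$. Fourier multipliers in $x$ commute with $Y$ and with multiplication by $v$.

The first lemma is an averaging lemma. Its proof uses the Fourier transform in $(x,v)$, in the manner of [BD].

**Lemma 4.2.** *If the $x$-frequencies of $W$ lie in $\{|\xi|\ge\lambda\}$, then for $0<\tau\le T$,*
$$
\int_0^\tau\!\!\int\|\mathbf W\|_{(-\sigma)}^2\,dx\,dt\lesssim\tau(\lambda\tau)^{-2\sigma}\mathcal E(W)^2.
$$

*Proof.* Let $Z(t,\xi,\eta)=\widehat{\mathbf W}(t,\xi,\eta-t\xi)$. Then $\partial_tZ=\widehat{Y\mathbf W}(t,\xi,\eta-t\xi)$. For a.e. $(\xi,\eta)$,
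$$
\sup_t|Z|^2\le|Z(0)|^2+2\int_0^T|Z||\partial_tZ|\,dt.
$$
Integrate in $(\xi,\eta)$, undo the translation in $\eta$, and apply the Cauchy–Schwarz inequality with weights $\langle\eta\rangle^{\pm1}$. This gives $\iint\sup_t|Z|^2\,d\xi\,d\eta\lesssim\mathcal E(W)^2$.

The quantity to be estimated is a constant multiple of
$$
\iint\int_0^\tau\langle\eta-t\xi\rangle^{-2\sigma}|Z|^2\,dt\,d\xi\,d\eta.
$$
We have $|\eta-t\xi|\ge|\xi||t-t_*|$ with $t_*=\eta\cdot\xi/|\xi|^2$. Since $2\sigma<1$, it follows that $\int_0^\tau\langle\eta-t\xi\rangle^{-2\sigma}dt\lesssim\tau(\tau|\xi|)^{-2\sigma}$, which proves the claim. $\square$

The second lemma passes from Lebesgue measure to $\mu$.

**Lemma 4.3.** *Let $\tau\le T$, $I=(\tau/2,\tau)$, $\lambda\tau\ge2$ and $s\in\{0,\sigma\}$. If the $x$-frequencies of $W$ lie in $\{|\xi|\le4\lambda\}$, then*
$$
\int_{I\times\mathbb R^3}\|W\|_{(-s)}^2\,d\mu\lesssim(\lambda\tau)^{-\alpha}\Big(\lambda\int_I\!\int\|\mathbf W\|_{(-s)}^2\,dx\,dt+\mathcal E(W)^2\Big).
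$$

*Proof.* Let $\Psi(t,x)=\|W(t,x)\|_{(-s)}^2$. Take a Schwartz function $K$ with $\widehat K=1$ on $B(0,4)$, and put $K_\lambda=\lambda^3K(\lambda\,\cdot)$. As $W=K_\lambda*_xW$, we have $\Psi\lesssim|K_\lambda|*_x\Psi$.

Since $\partial_tW=YW-\operatorname{div}_x(vW)\in L^2_{t,x}H_v^{-1}$, the function $\Psi(\cdot,x)$ is absolutely continuous for a.e. $x$, and
$$
|\partial_t\Psi|\le2\|YW\|_{(-1)}\|W\|_{(1)}+2\|\operatorname{div}_x(vW)\|_{(-s)}\|W\|_{(-s)}.
$$
Plancherel's theorem in $x$ then gives
$$
\int_I\!\int(\lambda\Psi+|\partial_t\Psi|)\,dx\,dt\lesssim\lambda\int_I\!\int\|\mathbf W\|_{(-s)}^2\,dx\,dt+\mathcal E(W)^2. \tag{4.1}
$$

Divide $I$ into intervals $J$ of equal length $\rho\in[1/(2\lambda),1/\lambda]$. For $t\in J$,
$$
\Psi(t,y)\le\Psi_J(y):=\int_J\big(\rho^{-1}\Psi+|\partial_t\Psi|\big)(t',y)\,dt'.
$$
Covering $\mathbb R^3$ by balls of radius $\rho$ and using (3.1), we obtain, for every $y$,
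$$
\int_{J\times\mathbb R^3}|K_\lambda(x-y)|\,d\mu(t,x)\lesssim(\lambda\tau)^{-\alpha}.
$$
Hence $\int_{J\times\mathbb R^3}\Psi\,d\mu\lesssim(\lambda\tau)^{-\alpha}\int\Psi_J\,dy$. Sum over $J$ and use (4.1). $\square$

*Proof of Theorem 4.1.* For $i,j\ge0$, set $\lambda_i=2^i/T$, $\tau_j=2^{-j}T$ and $I_j=(\tau_j/2,\tau_j)$. Let $\mu_j$ be the restriction of $\mu$ to $I_j\times\mathbb R^3$. Let $P_i$ be the Fourier multiplier $\chi(\xi/\lambda_i)$ in $x$, and let $W_i=(P_{i+1}-P_i)W$.

Fix an integer $n\ge1$. On $I_j$ we decompose
$$
W=\sum_{i\ge j+n}W_i+P_{j+n}U+P_{j+n}V,
$$
where $U(t,x,v)=W(0,x-tv,v)$ and $V=W-U$. The series converges in $L^2$, hence almost everywhere along a subsequence. As $\mu$ is absolutely continuous, Fatou's lemma allows us to use the triangle inequality in $L^2(\mu_j;H^{-\sigma})$.

**Step 1: High frequencies.** The frequencies of $W_i$ lie in $\{\lambda_i\le|\xi|\le4\lambda_i\}$. Also $\lambda_i\tau_j=2^{i-j}$ and $1-2\sigma=\alpha/2$. For $i>j$, Lemmas 4.2 and 4.3 give
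$$
\|W_i\|_{L^2(\mu_j;H^{-\sigma})}^2\lesssim2^{-\alpha(i-j)}\big(2^{(1-2\sigma)(i-j)}+1\big)\mathcal E(W_i)^2\lesssim2^{-\alpha(i-j)/2}\mathcal E(W_i)^2.
$$
By Plancherel's theorem, $\sum_i\mathcal E(W_i)^2\lesssim\mathcal E(W)^2$. Young's inequality for sequences yields
$$
\Big(\sum_j\Big\|\sum_{i\ge j+n}W_i\Big\|_{L^2(\mu_j;H^{-\sigma})}^2\Big)^{1/2}\lesssim2^{-\alpha n/4}(E+E_0). \tag{4.2}
$$

**Step 2: Low frequencies of the free evolution.** Let $\mathcal M$ be the Hardy–Littlewood maximal operator in $x$. Let $t\in I_j$, $0\le t'\le t$ and $|x-y|<t$. For $\phi\in L^2(\mathbb R^3)$,
$$
\big(|P_{j+n}\phi|+\tau_j|\nabla_xP_{j+n}\phi|\big)(x-t'v)\le C_n\langle v\rangle^3\mathcal M\phi(y). \tag{4.3}
$$
Indeed, $\lambda_{j+n}|x-t'v-y|\le2^{n+1}\langle v\rangle$. The kernels in (4.3) therefore have radially decreasing majorants, centred at $y$, with integral at most $C_n\langle v\rangle^3$.

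It follows that
$$
\|P_{j+n}U(t,x)\|_{(0)}\le C_n\big\|\langle v\rangle^3\mathcal MW(0,y,v)\big\|_{L^2_v}.
$$
The right-hand side does not depend on $j$. We apply (3.2) on all the intervals $I_j$ at once, and then the maximal theorem, to get
$$
\Big(\sum_j\|P_{j+n}U\|_{L^2(\mu_j;L^2)}^2\Big)^{1/2}\le C_nE_0. \tag{4.4}
$$

**Step 3: Low frequencies of the Duhamel term.** Write $P=P_{j+n}$. Duhamel's formula reads
$$
\begin{aligned}
PV(t,x,v)={}&\operatorname{div}_v\int_0^t(PF)(s,x-(t-s)v,v)\,ds\\
&+\int_0^t\big((t-s)\operatorname{div}_xPF+PG\big)(s,x-(t-s)v,v)\,ds.
\end{aligned}
$$
Let $t\in I_j$ and $|x-y|<t$. By (4.3) and the Cauchy–Schwarz inequality in $s$,
$$
\|PV(t,x)\|_{(-1)}\le C_n\tau_j^{1/2}\big\|\langle v\rangle^3\mathcal M(|F|+|G|)(s,y,v)\big\|_{L^2_{s,v}}.
$$
Thus (3.2) gives $\|PV\|_{L^2(\mu_j;H^{-1})}\le C_n\tau_j^{1/2}E$.

On the other hand, Lemma 4.3 with $s=0$, together with $\sup_t\|\mathbf W(t)\|_{L^2}\le\mathcal E(W)$, gives $\|PW\|_{L^2(\mu_j;L^2)}\le C_n(E+E_0)$. By (4.4), the same bound holds for $PV$. Using $\|\cdot\|_{(-\sigma)}\le\|\cdot\|_{(-1)}^\sigma\|\cdot\|_{(0)}^{1-\sigma}$ and Hölder's inequality, we find
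$$
\|P_{j+n}V\|_{L^2(\mu_j;H^{-\sigma})}\le C_n\tau_j^{\sigma/2}(E+E_0). \tag{4.5}
$$

Summing (4.5) in $j$ and adding (4.2) and (4.4), we arrive at
$$
\|W\|_{L^2(\mu;H^{-\sigma})}\le\big(C2^{-\alpha n/4}+C_nT^{\sigma/2}\big)(E+E_0)+C_nE_0.
$$
It remains to choose $n$ with $C2^{-\alpha n/4}\le\varepsilon$. $\square$

**Remark 4.4.** Carleson's condition alone would give no decay in Step 1. The Hölder exponent provides both summability and smallness there, much as Nash's estimate provides summability in [AP]. It also lets us take $\sigma<1/2$, which the Coulomb kernel requires.

## 5. Existence, uniqueness, and stability of bounded weak solutions

### 5.1. Absence of vacuum

Lower bounds for regular solutions were obtained in [HST1, HST2]. We give a barrier proof that applies to weak solutions.

**Lemma 5.1.** *Let $h\in\mathcal B_N$, and let $u$ be a bounded weak solution of (2.1) on $(0,T)$. Let $\underline u$ be smooth on $[0,T]\times\mathbb R^6$, with $\{\underline u>0\}$ bounded and $\underline u(0)\le u_0$. If $Y\underline u\le a:\nabla^2\underline u$ a.e. on $\{\underline u>u\}$, then $\underline u\le u$.*

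*Proof.* The function $U=\underline u-u$ satisfies
$$
YU=\operatorname{div}(a\nabla U)-b\cdot\nabla U+G,\qquad G=Y\underline u-a:\nabla^2\underline u-cu,
$$
and $G\le0$ on $\{U>0\}$. This set is bounded because $u\ge0$. After multiplying $U$ by a nonnegative cutoff equal to $1$ near it, Lemma 2.3 gives
$$
\frac d{dt}\iint U_+^2\le-\iint b\cdot\nabla(U_+^2)=-\iint cU_+^2\le0.
$$
Finally, $U_+(t)\to0$ in $L^2$ as $t\to0$. $\square$

**Proposition 5.2.** *Let $f_0$ satisfy (1.3).*

*(i) There is $t_1>0$, depending only on $\gamma,N,r,R$, such that for $h\in\mathcal B_N$, every bounded weak solution of (2.1) with datum $f_0$ satisfies*
$$
u\ge\delta/2\quad\text{on }(0,\min(t_1,T))\times B(x_0,r/4)\times B(v_0,r/2)
$$
*for each pair $(x_0,v_0)$ in (1.3).*

*(ii) If $T<\infty$ and $f\in\mathcal B_N$ is a bounded weak solution of (1.1), then $f\in\mathcal B_{N,m}$ for some $m=m(\gamma,N,\delta,r,R,T)>0$.*

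*Proof.* (i) Take $\phi\in C_c^\infty(B(0,r)\times B(0,r))$ with $0\le\phi\le1$ and $\phi=1$ on $B(0,r/2)\times B(0,r/2)$. Set
$$
\underline u=\delta\big(\phi(x-x_0-tv,v-v_0)-Lt\big).
$$
Then $Y\underline u=-\delta L$. By (2.2), Lemma 5.1 applies for $t\le1$ if $L=L(\gamma,N,r,R)$ is large. The claim follows with $t_1=\min\big(1/(2L),\,r/(4R+4)\big)$.

(ii) By (i), $\int f\,dv\ge\frac\delta2|B(0,r/2)|$ up to time $\min(t_1,T)$. We may thus assume that $t_1<T$. On $[0,t_1]$, set
$$
q=1-\frac t{t_1}+\frac{16|x-x_0|^2}{r^2}+\frac{|v-v_0|^2}{(2R+2)^2},\qquad
\underline u=\frac\delta2\big(e^{-\lambda q}-e^{-\lambda}\big).
$$
Then $\underline u(0)\le0$. On $\{\underline u>f\}$ we have $q<1$, so $|x-x_0|<r/4$ and $|v|\le3R+2$. By (i), we also have $|v-v_0|\ge r/2$ there. The lower bound in Lemma 2.2 shows that, on this set,
$$
a:\nabla^2\underline u-Y\underline u=\frac\delta2e^{-\lambda q}\big(\lambda^2a\nabla q\cdot\nabla q-\lambda\,a:\nabla^2q+\lambda Yq\big)\ge0
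$$
for a large $\lambda$ independent of $x_0$. Hence $f\ge\underline u$.

We have $q\le1/2$ when $t=t_1$, $|x-x_0|<r/8$ and $|v|<1$. Since $x_0$ is arbitrary, $f(t_1)\ge\delta'>0$ on $\mathbb R^3\times B(0,1)$. This is (1.3) with $r=1$ and $R=0$, so the argument can be repeated. The time in (i) does not depend on $\delta$. All later steps therefore have the same length, and finitely many of them cover $(0,T)$. $\square$

### 5.2. The contraction estimate

Fix $N,m$. Take $\alpha$ from Theorem 3.1 and $\sigma=\frac12-\frac\alpha4$. We use the weights
$$
\omega=\frac{\langle v\rangle^{12}}{\langle v\rangle^2+|x|^2},\qquad\varpi=\langle x\rangle^{-2}\langle v\rangle^5,
$$
which satisfy $\langle v\rangle^5\varpi\le\omega\le\langle x\rangle^{-2}\langle v\rangle^{12}$. For functions on $(0,T)\times\mathbb R^6$ with $T\le1$, set
$$
X(w)=\sup_t\|\omega w(t)\|_{L^2}+\big\|\omega|\nabla w|_v\big\|_{L^2},\qquad
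\|w\|_*=\|\omega w\|_{L^2}+\sup_{\mu\in\mathcal C_\alpha(T)}\|\varpi w\|_{L^2(\mu;H^{-\sigma})}.
$$
Since $\int\langle x\rangle^{-4}d\mu\lesssim1$, the quantity $\|w\|_*$ is finite whenever $\langle v\rangle^{23}w$ is bounded.

**Proposition 5.3.** *There are $T_0\in(0,1]$ and $C$, depending only on $\gamma,N,m$, with the following property. Let $T\le T_0$ and $h_1,h_2\in\mathcal B_{N,m}$. Let $u_i\in\mathcal B_N$ be a bounded weak solution of (2.1) with $h=h_i$, and let $w=u_1-u_2$. Then*
$$
X(w)\le C\|h_1-h_2\|_*+C\|\omega w(0)\|_{L^2}, \tag{5.1}
$$
$$
\|w\|_*\le\tfrac12\|h_1-h_2\|_*+C\|\omega w(0)\|_{L^2}. \tag{5.2}
$$

*Proof.* Put $\varphi=h_1-h_2$, and let $a,b,c$ be the coefficients associated with $h_1$. Then
$$
Yw=\operatorname{div}J,\qquad J=a\nabla w-bw+H,\qquad H=a[\varphi]\nabla u_2-b[\varphi]u_2.
$$

**Step 1: The source term.** We show that
$$
\|\langle v\rangle^2\omega H\|_{L^2}\lesssim\|\varphi\|_*. \tag{5.3}
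$$
The function $\chi\Phi$ belongs to $W^{1,q}$ for all $1\le q<3/2$. As $\sigma<1/2$, Sobolev's embedding places it in $H^\sigma$. Multiplication by $\langle\cdot\rangle^{-5}$ is bounded on that space.

The function $v_*\mapsto((1-\chi)\Phi)(v-v_*)\langle v_*\rangle^{-5}$ and its gradient are bounded by $C\langle v\rangle^3\langle v_*\rangle^{-2}$. Consequently $\|\Phi(v-\cdot)\langle\cdot\rangle^{-5}\|_{(\sigma)}\lesssim\langle v\rangle^3$, and by duality
$$
\langle v\rangle^2\omega\,|a[\varphi]|\lesssim\langle v\rangle^{17}\|\varpi\varphi(t,x)\|_{(-\sigma)}.
$$
Theorem 3.1 now bounds the contribution of $a[\varphi]\nabla u_2$ by $C\|\varphi\|_*$.

For the other term, we use
$$
|v-v_*|^{\gamma+1}\le|v-v_*|^{-2}\mathbf 1_{|v-v_*|\le1}+\langle v\rangle^2\langle v_*\rangle^2.
$$
Young's inequality and the decay of $u_2$ give
$$
\|\langle v\rangle^2\omega\,b[\varphi]u_2\|_{L^2_v}\lesssim\langle x\rangle^{-2}\|\langle v\rangle^4\varphi\|_{L^2_v}\le\|\omega\varphi\|_{L^2_v}.
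$$
This proves (5.3).

**Step 2: The energy estimate.** By Theorem 3.1, $\langle x\rangle^{-2}\langle v\rangle^{17}\nabla u_i\in L^2((0,T)\times\mathbb R^6)$. We may therefore use (2.4) for $w$ with $\psi=\omega\chi(x/n)\chi(v/n)$, let $n\to\infty$ by dominated convergence, and integrate from $t=0$.

We have $|Y\omega|\le\omega$. Also $\nabla\omega=\kappa\langle v\rangle^{-2}\omega v$ with $10\le\kappa(x,v)\le12$. By (2.2) and (2.3),
$$
Y(\omega^2)+4a\nabla\omega\cdot\nabla\omega+2\omega\,b\cdot\nabla\omega+c\omega^2\le C\omega^2.
$$
Moreover, $|H\cdot\nabla(\omega^2w)|\lesssim\omega^2\langle v\rangle^{3/2}|H|(|\nabla w|_v+|w|)$. Using the lower bound in Lemma 2.2, we obtain
$$
\frac d{dt}\|\omega w\|_{L^2}^2+\frac{c_0}2\big\|\omega|\nabla w|_v\big\|_{L^2}^2\le C\|\omega w\|_{L^2}^2+C\|\langle v\rangle^2\omega H\|_{L^2}^2,
$$
with norms taken in $(x,v)$. Gronwall's lemma and (5.3) give (5.1) for every $T\le1$.

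**Step 3: The embedding.** The function $W=\varpi w$ satisfies $YW=\operatorname{div}F+G$, with
$$
F=\varpi J,\qquad G=-\nabla\varpi\cdot J+(Y\varpi)w.
$$
We have $|\nabla w|+|a\nabla w|\lesssim\langle v\rangle^{3/2}|\nabla w|_v$ and $|b|\lesssim\langle v\rangle^2$. Also $|\nabla\varpi|\lesssim\varpi$ and $|Y\varpi|\lesssim\langle v\rangle\varpi$. Hence
$$
\langle v\rangle^3(|W|+|\nabla W|+|F|+|G|)\lesssim\omega\,(|w|+|\nabla w|_v+|H|).
$$
In the notation of Theorem 4.1, (5.1) and (5.3) give $E\lesssim\|\varphi\|_*+\|\omega w(0)\|_{L^2}$, and clearly $E_0\le\|\omega w(0)\|_{L^2}$. Since $\|\omega w\|_{L^2}\le T^{1/2}X(w)$, that theorem yields
$$
\|w\|_*\le C\big(\varepsilon+C_\varepsilon T^{\sigma/2}+T^{1/2}\big)\big(\|\varphi\|_*+\|\omega w(0)\|_{L^2}\big)+C_\varepsilon\|\omega w(0)\|_{L^2}.
$$
Choosing first $\varepsilon$ and then $T_0$ proves (5.2). $\square$

### 5.3. Main result

Write $\omega_{x_0}(x,v)=\omega(x-x_0,v)$.

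**Theorem 5.4.** *Let $-3\le\gamma\le1$.*

*(i) Let $f,g\in\mathcal B_{N,m}$ be bounded weak solutions of (1.1) on $(0,T)$, with data $f_0,g_0$. For all $x_0\in\mathbb R^3$ and $0<t<T$,*
$$
\|\omega_{x_0}(f-g)(t)\|_{L^2}\le Ce^{Ct}\|\omega_{x_0}(f_0-g_0)\|_{L^2}, \tag{5.4}
$$
*where $C$ depends only on $\gamma,N,m$. Inequality (1.6) holds as well.*

*(ii) If $f_0$ satisfies (1.2) and (1.3), then for every $T<\infty$ there is at most one bounded weak solution of (1.1) on $(0,T)$.*

*(iii) Under the same assumptions, such a solution exists for some $T>0$ depending only on $\gamma,N_0,\delta,r,R$.*

*Proof.* We prove stability and uniqueness first, and then construct the solution by iteration.

**Step 1: Stability.** By translation, we may take $x_0=0$. Apply Proposition 5.3 on $(0,\min(T,T_0))$ with $h_1=u_1=f$ and $h_2=u_2=g$. As $\|f-g\|_*$ is finite, (5.2) gives
$$
\|f-g\|_*\lesssim\|\omega(f_0-g_0)\|_{L^2}.
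$$
By (5.1), the same bound holds for $X(f-g)$. Repeating this on successive intervals of length $T_0$ proves (5.4).

To get (1.6), square (5.4) and integrate in $x_0$, using $\int\omega_{x_0}^2\,dx_0=\pi^2\langle v\rangle^{23}$.

**Step 2: Uniqueness.** Two bounded weak solutions with datum $f_0$ belong to $\mathcal B_N$ for some $N$. By Proposition 5.2(ii), they belong to $\mathcal B_{N,m}$ for some $m>0$. They coincide by (5.4).

**Step 3: Existence.** Set $N=2N_0$ and $m=\frac\delta2|B(0,r/2)|$. Take $T_0$ from Proposition 5.3, $t_1$ from Proposition 5.2(i), and $L$ from Proposition A.1. Let $T=\min(T_0,t_1,L^{-1}\log2)$.

The time-independent function $f^0=f_0$ belongs to $\mathcal B_{N,m}$. Given $f^n\in\mathcal B_{N,m}$, let $f^{n+1}$ be a solution of (2.1), with $h=f^n$ and datum $f_0$, provided by Proposition A.1. It belongs to $\mathcal B_N$ by the choice of $T$, and to $\mathcal B_{N,m}$ by Proposition 5.2(i).

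Proposition 5.3 gives $\|f^{n+1}-f^n\|_*+X(f^{n+1}-f^n)\lesssim2^{-n}$ for $n\ge1$. Thus $f^n$ converges a.e. to some $f\in\mathcal B_{N,m}$, with $\omega f^n\to\omega f$ in $C([0,T];L^2)$ and $\nabla f^n\to\nabla f$ in $L^2_{\rm loc}$. The coefficients $a[f^n]$ and $b[f^n]$ converge a.e. and are locally uniformly bounded. Passing to the limit, we see that $f$ is a bounded weak solution of (1.1). $\square$

**Remark 5.5.** By uniqueness, a datum that is periodic in $x$ gives a periodic solution. Integrating the square of (5.4) over $x_0$ in a period cell gives (1.6) on the torus. Theorem 5.4 therefore also holds on $\mathbb T^3\times\mathbb R^3$.

## Appendix A. The linear Cauchy problem

**Proposition A.1.** *Let $T<\infty$ and $h\in\mathcal B_{N,m}$, and let $f_0$ satisfy (1.2). There is a bounded weak solution $u$ of (2.1) with datum $f_0$ such that*
$$
0\le u\le N_0e^{Lt}\langle v\rangle^{-23},\qquad L=L(\gamma,N)>0.
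$$

*Proof.* Let $\overline u=N_0e^{Lt}\langle v\rangle^{-23}$. By (2.2) and (2.3), for $L$ large,
$$
a:\nabla^2\overline u+c\overline u=\Big(c-23\frac{\operatorname{tr}a}{\langle v\rangle^2}+575\frac{av\cdot v}{\langle v\rangle^4}\Big)\overline u\le L\overline u=Y\overline u.
$$

Restrict $h$ and $f_0$ to $x\in(-n,n)^3$, and regard this cube as a torus $\mathbb T_n$. On $\mathbb T_n\times B(0,n)$ the coefficients are bounded and uniformly elliptic. Lions's variant of the Lax–Milgram theorem, applied as in [D, Appendix A], gives a solution
$$
u_n\in L^2\big((0,T)\times\mathbb T_n;H_0^1(B(0,n))\big)
$$
with datum $f_0$.

Mollification in $x$, as in Lemma 2.3, justifies testing with $(-u_n)_+$ and $(u_n-\overline u)_+$. Both functions vanish at $t=0$ and on $\{|v|=n\}$. Gronwall's lemma then gives $0\le u_n\le\overline u$.

By (2.4), $(\nabla u_n)$ is bounded in $L^2((0,T)\times K)$ for every compact $K\subset\mathbb R^6$. A weak limit $u$ of a subsequence solves (2.1), satisfies $0\le u\le\overline u$, and takes the datum $f_0$ in the sense of distributions. Applying Lemma 2.3 to $\psi u$, with $\psi\in C_c^\infty(\mathbb R^6)$, shows that the datum is attained in $L^2_{\rm loc}$. $\square$

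## References

[AGS] R. Alonso, M. P. Gualdani, W. Sun, *The $\mathcal M$-operator and uniqueness of nonlinear kinetic equations*, preprint, 2025.

[AP] P. Auscher, P. Portal, *Stochastic and deterministic parabolic equations with bounded measurable coefficients in space and time: well-posedness and maximal regularity*, arXiv preprint, 2023.

[B] F. Bouchut, *Hypoelliptic regularity in kinetic equations*, J. Math. Pures Appl. 81 (2002).

[BD] F. Bouchut, L. Desvillettes, *Averaging lemmas without time Fourier transform and application to discretized kinetic equations*, Proc. Roy. Soc. Edinburgh Sect. A 129 (1999).

[CSS] S. Cameron, L. Silvestre, S. Snelson, *Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018).

[CMS] R. R. Coifman, Y. Meyer, E. M. Stein, *Some new function spaces and their applications to harmonic analysis*, J. Funct. Anal. 62 (1985).

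[D] P. Degond, *Global existence of smooth solutions for the Vlasov–Fokker–Planck equation in 1 and 2 space dimensions*, Ann. Sci. École Norm. Sup. 19 (1986).

[DS] D. Deng, S. Sakamoto, *Uniqueness and zeroth-order analysis of weak solutions to the non-cutoff Boltzmann equation*, preprint, 2026.

[DV] L. Desvillettes, C. Villani, *On the spatially homogeneous Landau equation for hard potentials, Part I*, Comm. Partial Differential Equations 25 (2000).

[F] N. Fournier, *Uniqueness of bounded solutions for the homogeneous Landau equation with a Coulomb potential*, Comm. Math. Phys. 299 (2010).

[GIMV] F. Golse, C. Imbert, C. Mouhot, A. F. Vasseur, *Harnack inequality for kinetic Fokker–Planck equations with rough coefficients and application to the Landau equation*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 19 (2019).

[GLPS] F. Golse, P.-L. Lions, B. Perthame, R. Sentis, *Regularity of the moments of the solution of a transport equation*, J. Funct. Anal. 76 (1988).

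[HST1] C. Henderson, S. Snelson, A. Tarfulea, *Local existence, lower mass bounds, and a new continuation criterion for the Landau equation*, J. Differential Equations 266 (2019).

[HST2] C. Henderson, S. Snelson, A. Tarfulea, *Local solutions of the Landau equation with rough, slowly decaying initial data*, Ann. Inst. H. Poincaré Anal. Non Linéaire 37 (2020).

[HW] C. Henderson, W. Wang, *Kinetic Schauder estimates with time-irregular coefficients and uniqueness for the Landau equation*, Discrete Contin. Dyn. Syst. 44 (2024).

[KT] H. Koch, D. Tataru, *Well-posedness for the Navier–Stokes equations*, Adv. Math. 157 (2001).

[ST] S. Snelson, S. A. Taylor, *Existence of smooth solutions to the Landau equation with hard potentials and irregular initial data*, preprint, 2024.

[S] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.

[WZ] W. Wang, L. Zhang, *The $C^\alpha$ regularity of weak solutions of ultraparabolic equations*, Discrete Contin. Dyn. Syst. 29 (2011).
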